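\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\dv}{div}

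\begin{document}

\title{Discontinuity of passive scalars in the Kraichnan model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the pathwise regularity of a passive scalar advected by the incompressible Kraichnan velocity field on $\R^d$, $d\ge2$, with H\"older exponent $\alpha$ and no molecular diffusivity. We prove that the scalar is discontinuous when $\alpha<1$ is close to $1$. More precisely, given $\eta>0$ and $\alpha$ close enough to $1$, every solution with bounded, square-integrable initial datum has the following property almost surely, at almost every time. In each ball it is either constant, or it is discontinuous on a set of Hausdorff dimension at least $d-\eta$ and lies in no space $W^{\sigma,p}$ with $\sigma p>\eta$. For smooth non-constant data the discontinuities are present at all small positive times. With a Gaussian source, and hence in the statistically stationary regime, they are present almost surely at each fixed time. The proof constructs a branching family of fronts that sharpen without losing amplitude, and uses the closed equation for the mean of the scalar to reach arbitrary data and times.
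\end{abstract}

\tableofcontents

\section{Introduction}

Kraichnan's model \cite{Kr68,Kr94} describes a scalar $\theta$ transported by a Gaussian, divergence-free velocity field that is white in time and H\"older continuous in space, with exponent $\alpha\in(0,1)$. The correlation functions of $\theta$ solve closed linear equations. This has made the model the reference example for anomalous scaling in turbulence; see \cite{GK95,CFKL95} and the review \cite{FGV01}. The most visible structures in a turbulent scalar are \emph{fronts}, or \emph{cliffs}, across which it changes by a large amount over a very short distance. They are held responsible for the saturation of the scaling exponents at high order. For the Kraichnan model, saturation was predicted in \cite{BL98} and observed numerically for $\alpha$ close to $1$ in \cite{CLMV00,CLMV01}. See \cite{ISSY18} for Navier--Stokes flows.

The rigorous theory goes back to Le Jan and Raimond \cite{LR02}, who constructed the unique solution at zero diffusivity; see also \cite{LoRo04}. The solution dissipates energy \cite{Ro24,DGP}, and it is regularized by the flow. Square-integrable data enter $H^\sigma$ for every $\sigma<1-\alpha$ \cite{GGM,DGP,Ro25}, and they become bounded \cite{DGP}. In the opposite direction, \cite{DGP} shows that the exponent $1-\alpha$ is sharp in mean square. Bagnara and Pappalettera \cite{BP} prove that, for generic data in $L^1\cap L^\infty$, the solution is not in $L^p(\Omega\times[0,T];W^{\sigma,p})$ when $p>2$ and $\sigma p>2(1-\alpha)$. As they point out, their result concerns intervals starting at time $0$, and gives no information on later times or on stationary regimes. Intermittency has been proved for other velocity fields in \cite{HR25,AZ}.

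These results leave open a basic question: is the scalar a continuous function, or can a front become infinitely sharp? The smoothing from $L^2$ to $L^\infty$ is the first half of a De Giorgi--Nash theorem. Moreover, for certain steady self-similar flows, H\"older estimates that are uniform in the diffusivity do hold \cite{ABK}. One might therefore expect continuity. We show that it fails when $\alpha$ is close to $1$, for every nonzero bounded and square-integrable datum, and on a set of almost full dimension. To our knowledge, it was not known for any $\alpha$ that continuity can be lost. The paper is organized as follows.

Section~\ref{sec:def} defines the model and states the results. Theorem~\ref{thm:main} treats general data, Theorem~\ref{thm:smooth} smooth data at all small times, and Theorem~\ref{thm:forced} the forced equation.

Section~\ref{sec:flows} concerns the flows of the mollified velocity fields. For $\alpha$ close to $1$ they are locally close to a linear flow, on an event that does not depend on the mollification (Proposition~\ref{prop:linearization}). Pointwise bounds on the scalar are then transported without any loss, although the equation is dissipative.

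Section~\ref{sec:cascade} contains the main construction, Theorem~\ref{thm:cascade}. A front is represented by two small balls, with $\theta$ high on one and low on the other. Their distance is $e^{c/(1-\alpha)}$ times their radius, so that the strain acting on their separation differs slightly from the strain acting on each ball. A change of measure then shows that one such pair produces, on average, almost $L^d$ pairs that are $L$ times smaller. Here we use classical facts on isotropic linear flows \cite{LJ85,BH86}. Distinct pairs are strongly correlated, since the correlations of the strain decay only like $|x|^{-2(1-\alpha)}$. We control them by adapting Neveu's martingale proof of hypercontractivity \cite{Ne76}; the corresponding H\"older inequality for Gaussian vectors is in \cite{CDP15}. The dimension bound follows from the mass distribution principle, as is usual for random Cantor sets \cite{Fa}.

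Section~\ref{sec:proofs} deduces the main theorems. The mean of the scalar solves the heat equation, so it is smooth and supplies initial fronts at every time. A second moment argument transfers the resulting discontinuities from the mean to the scalar itself. Appendix~\ref{app} collects the estimates on the covariance.

\medskip
\textbf{Notation:} Throughout, $d\ge2$ and $\eps=1-\alpha\in(0,1/4]$. Balls are open, $\|\cdot\|$ is the operator norm of a matrix, and $\dim$ is Hausdorff dimension. We write $[z]_\varrho=(|z|^2+\varrho^2)^{1/2}$ and $P_u=e^{u\Delta/2}$. Inequalities between functions on $\R^d$ hold almost everywhere. The constants $c,C$ may change from line to line.

\section{Definitions and main results}\label{sec:def}

For $m\in(0,1]$ let
\begin{equation}\label{eq:Q}
Q_m(x)=2\eps\int_{\R^d}e^{i\xi\cdot x}\Big(I-\frac{\xi\xi^\top}{|\xi|^2}\Big)\frac{d\xi}{(m^2+|\xi|^2)^{d/2+\alpha}} .
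\end{equation}
Its reproducing kernel Hilbert space $\cH$ consists of the divergence-free fields $u$ for which
\[
\|u\|_{\cH}^2=c_d\,\eps^{-1}\int(m^2+|\xi|^2)^{d/2+\alpha}|\hat u(\xi)|^2d\xi<\infty .
\]
Let $(e_k)_{k\ge1}$ be an orthonormal basis of $\cH$, let $(\beta^k)_{k\ge1}$ be independent Brownian motions, and set $W(t,x)=\sum_ke_k(x)\beta^k_t$. We write $(\cF_t)$ for the augmented filtration of $W$, and $\cF^s$ for the $\sigma$-algebra of its increments after time $s$.

The Kraichnan model is the case $m=1$; the factor $2\eps$ in \eqref{eq:Q} only fixes the unit of time. Write $Q_1(0)=\kappa I$. The equation $d\theta+\circ\,dW\cdot\nabla\theta=0$, started from $f$ at time $s$, is understood in the It\^o form
\begin{equation}\label{eq:spde}
\langle\theta_t,\varphi\rangle=\langle f,\varphi\rangle+\sum_k\int_s^t\langle\theta_u,e_k\cdot\nabla\varphi\rangle\,d\beta^k_u+\frac\kappa2\int_s^t\langle\theta_u,\Delta\varphi\rangle\,du,\qquad\varphi\in C_c^\infty(\R^d).
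\end{equation}
A \emph{datum at time $s$} is an $\cF_s$-measurable $f$ whose norm in $L^2\cap L^\infty$ is bounded by a deterministic constant. Solutions are adapted, weakly continuous in time, and bounded in the same sense.

Fix a smooth radial probability density $\chi$ supported in the unit ball. For $\ell>0$ put $u^\ell(x)=\int\chi(y)u(x-\ell y)dy$. Let $\Phi^\ell_{s,t}$ be the stochastic flow of $dY=\sum_ke_k^\ell(Y)d\beta^k$. By \cite[Theorem 4.6.5]{Ku}, it is smooth in $(x,\ell)\in\R^d\times(0,\infty)$, with derivatives that are jointly continuous in $(s,t,x,\ell)$. By homogeneity and incompressibility, $\sum_ke_k^\ell\cdot\nabla e_k^\ell=0$. Hence the It\^o and Stratonovich forms agree, and $\Phi^\ell_{s,t}$ is a volume-preserving diffeomorphism.

The other values of $m$ arise by scaling. If $W$ has covariance $Q_1$ and $r\le1$, then
\begin{equation}\label{eq:scaling}
r^{-1}\big(W(s+r^{2\eps}t,rx)-W(s,rx)\big)
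\end{equation}
has covariance $Q_r$, and its mollified flows are $x\mapsto r^{-1}\Phi^{r\ell}_{s,s+r^{2\eps}t}(rx)$.

The next result is standard \cite{LR02,LoRo04,DGP}. We recall the argument because we need this particular approximation.

\begin{proposition}[Well-posedness]\label{prop:wp}
For each datum $f$ at time $s$, equation \eqref{eq:spde} has a unique solution $\theta_t=K_{s,t}f$. As $\ell\to0$, $f\circ(\Phi^\ell_{s,t})^{-1}$ converges to $\theta$ weakly in $L^2(\Omega\times[s,s']\times\R^d)$, for every $s'>s$.
\end{proposition}

\begin{proof}
The function $f\circ(\Phi^\ell_{s,t})^{-1}$ has the same $L^p$ norms as $f$. It solves \eqref{eq:spde} with $e_k^\ell$ in place of $e_k$, and with a constant $\kappa^\ell\to\kappa$. Since $\sum_k|e_k^\ell-e_k|^2\to0$ uniformly, every weak limit point has a version that is a solution.

Let $\theta$ be the difference of two solutions. Let $Z$ be the stochastic exponential of $\sum_{k\le n}\int\phi_k\,d\beta^k$, where the $\phi_k$ are bounded and deterministic. Then $u_t=\E[Z_t\theta_t]$ is bounded in $L^2$ and solves $\partial_tu+\dv(u\sum_k\phi_ke_k)=\frac\kappa2\Delta u$ with $u_s=0$. The drift is bounded, so $u=0$ by Duhamel's formula. The variables $Z_t$ are total in $L^2(\cF_t)$, and hence $\theta=0$.
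\end{proof}

We allow data of the form $f+b$ with $b\in\R$, by setting $K_{s,t}(f+b)=K_{s,t}f+b$. The operators $K_{s,t}$ are linear and preserve order. By uniqueness, $K_{s,t}=K_{u,t}K_{s,u}$ for $s\le u\le t$, and solutions are time-homogeneous Markov processes. For a deterministic datum $g$ and $s\le t$ we have
\begin{equation}\label{eq:moments}
\E[K_{0,t}g\mid\cF^s]=K_{s,t}P_{\kappa s}g,\qquad \E[(K_{0,t}g)^2\mid\cF^s]\le K_{s,t}P_{\kappa s}(g^2).
\end{equation}
Indeed, the first conditional expectation solves \eqref{eq:spde} from time $s$, with datum $\E[K_{0,s}g]=P_{\kappa s}g$. The inequality follows because $g^2\ge2bg-b^2$ for all rational $b$, so that $K_{0,t}(g^2)\ge(K_{0,t}g)^2$.

\subsection{Discontinuity of solutions}

For $g\in L^1_{\rm loc}(\R^d)$ let
\[
\osc(g,x)=\lim_{r\to0}\Big(\operatorname*{ess\,sup}_{B(x,r)}g-\operatorname*{ess\,inf}_{B(x,r)}g\Big),\qquad\Disc(g)=\{x:\osc(g,x)>0\}.
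\]
Every representative of $g$ is discontinuous at every point of $\Disc(g)$.

\begin{definition}\label{def:rough}
Let $\eta\in(0,1)$ and let $U$ be a ball. We call $g$ \emph{$\eta$-rough in $U$} if $\dim(\Disc(g)\cap U)\ge d-\eta$, and $g\notin W^{\sigma,p}(U)$ whenever $\sigma\in(0,1)$, $p\in[1,\infty)$ and $\sigma p>\eta$.
\end{definition}

It suffices to consider rational $\sigma$ and $p$. Therefore the functions that are not $\eta$-rough in $U$ form a countable union of linear subspaces of $L^1_{\rm loc}$. These subspaces are Borel: the sets $\{\osc(g,\cdot)\ge1/n\}$ are closed, so their dimension can be computed locally from finite covers by rational balls.

In the next three theorems $m=1$, and $\alpha_0=\alpha_0(d,\eta)<1$ is the constant of Theorem~\ref{thm:cascade}. The proofs are given in Section~\ref{sec:proofs}.

\begin{theorem}[Solutions are locally constant or discontinuous]\label{thm:main}
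Let $\eta\in(0,1)$ and $\alpha\in(\alpha_0,1)$. Let $\theta_0\in L^2\cap L^\infty$ and $\theta_t=K_{0,t}\theta_0$.
\begin{enumerate}[label=(\roman*)]
\item Almost surely, for almost every $t>0$ and every ball $U$, the function $\theta_t$ is either constant on $U$ or $\eta$-rough in $U$.
\item If $\theta_0\ne0$, then $\P(\theta_t\text{ is $\eta$-rough in }U)>0$ for every $t>0$ and every ball $U$.
\end{enumerate}
\end{theorem}

\begin{remark}
Suppose that $\theta_0$ is also integrable and $\int\theta_0\ne0$. Then $\|\theta_t\|_{L^1}\le\|\theta_0\|_{L^1}$, and testing \eqref{eq:spde} with dilated cutoff functions shows that $\int\theta_t$ is conserved. So $\theta_t$ is never constant on $\R^d$. Almost surely, $\dim\Disc(\theta_t)\ge d-\eta$ for almost every $t>0$.
\end{remark}

\begin{theorem}[Instantaneous loss of continuity]\label{thm:smooth}
Let $\eta\in(0,1)$ and $\alpha\in(\alpha_0,1)$. Suppose that $f\in L^2\cap L^\infty$ is $C^1$ and not constant on a ball $U$. Almost surely there is $t_*>0$ such that $K_{0,t}f$ is $\eta$-rough in $U$ for all $t\in(0,t_*)$.
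\end{theorem}

\begin{theorem}[The forced scalar]\label{thm:forced}
Let $\eta,\alpha,f,U$ be as in Theorem~\ref{thm:smooth}. Let $\Theta$ be a random element of $L^1_{\rm loc}$, and let $\beta^0$ be a Brownian motion independent of $(W,\Theta)$. For every $t>0$, the field
\begin{equation}\label{eq:forced}
\Theta+\int_0^tK_{u,t}f\,d\beta^0_u
\end{equation}
is almost surely $\eta$-rough in $U$. The integral is a Wiener integral, conditionally on $W$.
\end{theorem}

\begin{remark}
Add to the equation a Gaussian source that is white in time, independent of $W$, and has $f\,d\beta^0$ among its independent modes. By Duhamel's formula, the solution at time $t$ has the form \eqref{eq:forced}, where $\Theta$ collects the initial condition and the other modes. So Theorem~\ref{thm:forced} applies to statistically stationary states. For a smooth homogeneous source that is not constant in space, it applies in every ball.
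\end{remark}

\begin{remark}
By \cite[Theorem 1.3 and Corollary 4.5]{DGP}, the solution in Theorem~\ref{thm:main} belongs to $W^{\sigma,p}$ at almost every time if $p\ge2$ and $\sigma p<2(1-\alpha)$. Thus, wherever $\theta_t$ is not constant, the almost sure threshold for $\sigma p$ lies in $[2(1-\alpha),\eta]$ for all $p\ge2$. In particular it tends to $0$ as $\alpha\to1$, uniformly in $p$. We do not compute $\alpha_0$, and we make no claim for $\alpha\le\alpha_0$.
\end{remark}

\section{The mollified flows}\label{sec:flows}

We first explain how information on the flows passes to the solution.

\begin{lemma}\label{lem:transport}
Let $f$ be a datum at time $s$, let $B$ be a ball, and let $b\in\R$ and $\ell_0>0$. Let $\zeta\ge s$ be a bounded random time. Let $O_t\subset\R^d$ be random sets such that $\{(t,x):x\in O_t\}$ is open in $[s,\infty)\times\R^d$. Suppose that $O_t\subset\Phi^\ell_{s,t}(B)$ for all $\ell\le\ell_0$ and $t<\zeta$. Then, almost surely on the event $\{f\ge b\text{ on }B\}$, we have $K_{s,t}f\ge b$ on $O_t$ for all $t\in(s,\zeta]$.
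\end{lemma}

\begin{proof}
Consider the set of $(\omega,t,x)$ such that $f\ge b$ on $B$, $t<\zeta$ and $x\in O_t$. It does not depend on $\ell$, and $f\circ(\Phi^\ell_{s,t})^{-1}\ge b$ on it. By Proposition~\ref{prop:wp}, $K_{s,t}f\ge b$ almost everywhere on this set. Weak continuity in $t$ and openness give the claim for every $t\in(s,\zeta]$.
\end{proof}

\subsection{Equicontinuity}

In Lemmas~\ref{lem:pair} and~\ref{lem:equi} and in Proposition~\ref{prop:linearization}, $m\in(0,1]$ is arbitrary, and the constants depend neither on $m$ nor on $\eps$. We treat $\ell$ as an extra coordinate and write $\hat\Phi_{s,t}(x,\ell)=(\Phi^\ell_{s,t}(x),\ell)$. A \emph{trajectory} is a path $t\mapsto\hat\Phi_{s,t}(z)$ with $z\in\R^d\times(0,\infty)$.

\begin{lemma}\label{lem:pair}
There is $C_1=C_1(d)$ with the following property. Let $Z$ be the difference of two trajectories started at time $s$ from $\cF_s$-measurable points. If $\varrho,h>0$ and $u\ge C_1h\varrho^{-2\eps}$, then
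\[
\P\Big(\sup_{s\le t\le s+h}\Big|\log\frac{[Z_t]_\varrho}{[Z_s]_\varrho}\Big|>u\ \Big|\ \cF_s\Big)\le2\exp\Big(-\frac{u^2\varrho^{2\eps}}{C_1h}\Big).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:cov}(i), $Z$ is a martingale with $d\operatorname{tr}\langle Z\rangle_t\le C|Z_t|^{2\alpha}dt$. The first two derivatives of $\log[z]_\varrho$ are bounded by $[z]_\varrho^{-1}$ and $C[z]_\varrho^{-2}$. So the drift and the quadratic variation of $\log[Z]_\varrho$ grow at rate at most $C\varrho^{-2\eps}$. The claim follows from the exponential martingale inequality.
\end{proof}

\begin{lemma}\label{lem:equi}
Let $R\ge1$ and $a\ge4$, and assume that $a^{12\eps}\le2$ and $2C_1T\le\log a$. Let $\hat X$ be a trajectory with a deterministic starting point. Outside an event of probability at most $\pi(a,R,T)$, all trajectories $Y,Y'$ on $[0,T]$ satisfy
\[
\sup_{[0,T]}|Y-\hat X|\le R,\quad|Y_0-Y'_0|\le a^{-6}\quad\Longrightarrow\quad\sup_{[0,T]}|Y-Y'|\le a^{-3}.
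\]
Here $\pi(a,R,T)\to0$ as $a\to\infty$, and also as $T\to0$.
\end{lemma}

\begin{proof}
Put $\delta_j=a^{-3(j+2)}$. A \emph{$j$-interval} is a dyadic subinterval of $[0,T]$ of length $2^{-j}T$. Let $G_j(s)$ be the set of points of $\frac{\delta_j}{d+1}\Z^{d+1}$ that have positive last coordinate and lie within $R+2$ of $\hat X_s$. Let $E$ be the event that
\begin{equation}\label{eq:net}
\sup_{t\in[s,s']}|\hat\Phi_{s,t}(z)-\hat\Phi_{s,t}(z')|\le a(|z-z'|+\delta_j)
\end{equation}
for all $j\ge1$, all $j$-intervals $[s,s']$ and all $z,z'\in G_j(s)$. Apply Lemma~\ref{lem:pair} with $\varrho=\delta_j$ and $u=\log a$. Since $\delta_j^{2\eps}\ge2^{-1-j/2}$, we obtain
\[
\P(E^c)\le\pi(a,R,T):=\sum_{j\ge1}2^{j+1}\Big(\frac{CR}{\delta_j}\Big)^{2d+2}\exp\Big(-\frac{2^{j/2}(\log a)^2}{2C_1T}\Big).
\]
This quantity has the stated limits.

Work on $E$. Fix $\ell_*>0$, and consider only trajectories whose last coordinate is at least $\ell_*$. We prove the following statement by downward induction on $j\ge0$.
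\begin{quote}
$(S_j)$\quad If $|Y-\hat X|\le R+1-2^{-j}$ on a $j$-interval, and $|Y-Y'|\le\delta_j$ at its left endpoint, then $|Y-Y'|\le\delta_{j-1}$ on the whole interval.
\end{quote}
The derivative of $\hat\Phi_{s,t}$ is jointly continuous and equals the identity when $s=t$. By compactness, $(S_j)$ holds for all large $j$.

Assume $(S_{j+1})$, and let $Y,Y'$ be as in $(S_j)$. Let $[s,s']$ be one half of the $j$-interval, and suppose that $|Y_s-Y'_s|\le b$, where $\delta_j\le b\le2a\delta_j$. Round all coordinates of $Y_s$ and $Y'_s$ upwards, to obtain points $z,z'\in G_{j+1}(s)$ within $\delta_{j+1}$ of them. For $t\in[s,s']$, $(S_{j+1})$ and \eqref{eq:net} give
\[
|Y_t-\hat\Phi_{s,t}(z)|\le\delta_j,\qquad|\hat\Phi_{s,t}(z)-\hat\Phi_{s,t}(z')|\le a(b+3\delta_{j+1})\le ab+\delta_j .
\]
Note that $ab+3\delta_j\le2ab\le\delta_{j-1}\le2^{-j-1}$. Hence the trajectory of $z'$ stays within $R+1-2^{-j-1}$ of $\hat X$, and $(S_{j+1})$ gives $|\hat\Phi_{s,t}(z')-Y'_t|\le\delta_j$. Altogether, $|Y-Y'|\le2ab$ on $[s,s']$.

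We use this with $b=\delta_j$ on the first half and with $b=2a\delta_j$ on the second. Since $4a^2\delta_j\le\delta_{j-1}$, this proves $(S_j)$. The lemma is $(S_0)$, because $\ell_*$ was arbitrary.
\end{proof}

\begin{lemma}\label{lem:speed}
Let $m=1$, $\eps\le1/24$, $r\le1$ and $s>0$. Let $f$ be a deterministic datum with $f\ge b$ on $B(x,2r)$. With probability tending to $1$ as $h\to0$, we have $K_{u,s}f\ge b$ on $B(x,r)$ for almost every $u\in[s-h,s]$.
\end{lemma}

\begin{proof}
Rescale by \eqref{eq:scaling} from time $s-h$, so that the ball $B(x,r)$ becomes a unit ball $B(\bar x,1)$. Apply Lemma~\ref{lem:equi} with $a=R=4$, with $\hat X$ started at $(\bar x,1)$, and to the trajectories from a finite $a^{-6}$-net of $\bar B(\bar x,2)\times(0,1]$. With probability tending to $1$, these finitely many trajectories move by less than $1/8$. In that case all trajectories from $\bar B(\bar x,2)\times(0,1]$ move by less than $1/4$.

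By Brouwer's theorem, for each $\ell\le1$ these trajectories cover $B(\bar x,1)$ at all times. In the original variables it follows that $B(x,r)\subset\Phi^\ell_{u,t}(B(x,2r))$ for $s-h\le u\le t\le s$ and $\ell\le r$. We conclude by Lemma~\ref{lem:transport} and Fubini's theorem.
\end{proof}

\subsection{Linearization}

Set $X^x_t=\Phi^1_{0,t}(x)$ and $M^x_t=\nabla\Phi^1_{0,t}(x)$. Then $\det M^x_t=1$, and
\[
dM^x_t=dS^x_t\,M^x_t,\qquad S^x_t=\sum_k\int_0^t\nabla e_k^1(X^x_u)\,d\beta^k_u .
\]

\begin{proposition}[Uniform linearization]\label{prop:linearization}
Let $T,R\ge1$ and $\vartheta,p\in(0,1)$. If $\eps$ is small enough, then for all $m\in(0,1]$ and $x\in\R^d$,
\[
\P\Big(\sup_{t\le T}\|M^x_t\|\le R,\ \ \sup_{t\le T,\ \ell\le1,\ |y|\le1}|\Phi^\ell_{0,t}(x+y)-X^x_t-M^x_ty|>\vartheta\Big)\le p .
\]
\end{proposition}

\begin{proof}
First fix $(y,\ell)$. Put $Y_t=\Phi^\ell_{0,t}(x+y)-X^x_t$, and stop all processes when $|Y|$ reaches $R+1$. By Lemma~\ref{lem:cov}(ii) with $\varrho=1$,
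\[
d(Y-M^xy)=dS^x\,(Y-M^xy)+dN,\qquad d\operatorname{tr}\langle N\rangle_t\le C\eps R^4dt .
\]
The bracket of $S^x$ has bounded rate, by Lemma~\ref{lem:cov}(iii). The inequalities of Doob and Gronwall give $\E\sup_{t\le T}|Y_t-M^x_ty|^2\le C_{T,R}\,\eps$ for the stopped processes. If this supremum is at most $\vartheta/2$ and $\sup\|M^x\|\le R$, then stopping has not occurred.

Now choose $a\ge\max(4,e^{2C_1T})$ such that $a^{-3}+Ra^{-6}\le\vartheta/2$ and $\pi(a,R+2,T)\le p/2$. Take a finite $a^{-6}$-net of $\bar B(0,1)\times(0,1]$. For small $\eps$, the probability that $\sup\|M^x\|\le R$ and that the error exceeds $\vartheta/2$ at some point of the net is at most $p/2$. Lemma~\ref{lem:equi}, with $\hat X=(X^x,1)$, extends the bound to all $(y,\ell)$.
\end{proof}

\section{A cascade of fronts}\label{sec:cascade}

Fix $\eta\in(0,1)$ and set
\begin{equation}\label{eq:D}
\gamma=\frac{\eta}{8d},\qquad D=(1-\gamma)^{-1/(2\eps)} .
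\end{equation}
Thus $D^{-2\eps}=1-\gamma$, and $D\to\infty$ as $\eps\to0$.

\begin{definition}
A \emph{pair of size $r$} is a point $(x,y)\in(2r\Z^d)^2$ with $Dr/2\le|x-y|\le2Dr$. Its \emph{first ball} is $B(x,r)$ and its \emph{second ball} is $B(y,r)$. The \emph{contrast} of a function on the pair is its average over the first ball minus its average over the second.
\end{definition}

\begin{theorem}[Cascade of fronts]\label{thm:cascade}
There is $\alpha_0=\alpha_0(d,\eta)\in[\frac{23}{24},1)$ such that the following holds for $m=1$ and $\alpha\in(\alpha_0,1)$. We have $D\ge20\sqrt d$, and there are integers $q,n_*\ge1$ and constants $L>1$, $r_*\in(0,1)$, $C_2$ and $0<t_1<L^{-2\eps}t_2$ with the property below. Write $J(r)=(t_1r^{2\eps},t_2r^{2\eps})$.

Let $s\ge0$, $r\le r_*$ and $n_0\ge n_*$. Let $\cP$ be a deterministic set of $n_0^q$ pairs of size $r$, and put $r_n=rL^{n_0-n}$. Then there is an event $G\in\cF^s$ with $\P(G)\ge1-e^{-n_0}$. On $G$, for every $t\in s+J(r)$ and all $n$ above a deterministic threshold depending on $t$, there is a nonempty finite $\cF^s$-measurable set $\cP_n(t)$ of pairs of size $r_n$, and these sets satisfy:
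\begin{enumerate}[label=(\roman*)]
\item Let $f$ be a datum at time $s$ and let $b\in\R$. Almost surely on $G$, if $f\ge b$ on the first balls of $\cP$, then $K_{s,t}f\ge b$ on the first balls of $\cP_n(t)$ for all such $t$ and $n$. The same holds for second balls, and for upper bounds.
\item Let $U$ be a ball that contains the $C_2n_0r^\eps$-neighbourhood of the points of $\cP$. Let $g\in L^1_{\rm loc}$ and $c>0$. Suppose that, for infinitely many $n$, the function $g$ has contrast at least $c$ on a fraction at least $c$ of $\cP_n(t)$. Then $g$ is $\eta$-rough in $U$.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:proofcascade}, after an analysis of one generation.

\subsection{The limiting linear system}

Define the tensor
\begin{equation}\label{eq:C}
\cC_{ij,i'j'}=\int_{\mathbb S^{d-1}}(\delta_{ii'}-\omega_i\omega_{i'})\,\omega_j\omega_{j'}\,d\omega .
\end{equation}
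Let $S^0,\tilde S^+,\tilde S^-$ be independent matrix Brownian motions with covariances $(1-\gamma)\cC$, $\gamma\cC$ and $\gamma\cC$. Put $S^\pm=S^0+\tilde S^\pm$. For $i\in\{0,+,-\}$, let $dM^i=dS^i\,M^i$ with $M^i_0=I$.

The $S^i$ are traceless and $\sum_j\cC_{ij,jj'}=0$. So these equations also hold in the Stratonovich sense, and $\det M^i=1$. The law of the triple is invariant under conjugation by a rotation. Reversing time and changing the sign of the noise shows that, for fixed $\tau$,
\begin{equation}\label{eq:reversal}
\big((M^0_\tau)^{-1},(M^+_\tau)^{-1},(M^-_\tau)^{-1}\big)\overset{\rm law}=(M^0_\tau,M^+_\tau,M^-_\tau).
\end{equation}

\begin{lemma}\label{lem:linear}
There are $L>1$, $R\ge1$ and $T>\tau\ge1$, depending only on $d$ and $\gamma$, with the following property; $L$ can be taken arbitrarily large. Put $p_0=L^{-d-6d\gamma}$. For every $z$ with $1/2\le|z|\le2$, with probability at least $3p_0$,
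\begin{align*}
&\|M^i_t\|<R,\quad\|(M^i_t)^{-1}\|<R&&\text{for }t\in[0,T],\ i\in\{0,+,-\},\\
&\|(M^\pm_t)^{-1}\|<\frac{L}{8\sqrt d},\quad\frac9{16}<L|M^0_tz|<\frac{16}9&&\text{for }t\in[\tau,T].
\end{align*}
\end{lemma}

\begin{proof}
Let $\nu=|\mathbb S^{d-1}|\frac{d-1}{d(d+2)}$ and $\lambda=d\nu/2$. For a unit vector $v$, the vector $S^\pm_1v$ has variance $\nu$ in the direction of $v$, and variance $\frac{d+1}{d-1}\nu$ in each orthogonal direction. By It\^o's formula, $\log|M^\pm_tv|$ is a Brownian motion with variance $\nu$ and drift $\lambda$. Set
\[
L=e^{(1+\gamma)\lambda\tau},\qquad A=\big\{\|M^+_\tau\|\vee\|M^-_\tau\|\le L/(12\sqrt d)\big\}.
\]
Letting $v$ range over a basis, we get $\P(A^c)\le Ce^{-c\tau}$.

We now make $M^0$ expand faster without changing the law of $M^\pm$. The process
\[
S'=S^0-\frac{1-\gamma}{2-\gamma}(S^++S^-)
\]
has zero covariation with $S^+$ and $S^-$. Its covariance, and its cross-covariance with $S^0$, both equal $w\cC$, where $w=\gamma(1-\gamma)/(2-\gamma)$. Let
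\[
v_t=\frac{M^0_tv}{|M^0_tv|},\qquad N=\int v_t^\top dS^0_t\,v_t,\qquad N'=\int v_t^\top dS'_t\,v_t .
\]
Then $\log|M^0_tv|=(1-\gamma)\lambda t+N_t$. Moreover $\langle N\rangle_t=(1-\gamma)\nu t$ and $\langle N'\rangle_t=\langle N,N'\rangle_t=w\nu t$. Put $\mu=d\gamma/w\le3d$, and define
\[
\frac{d\tilde\P}{d\P}=\exp\big(\mu N'_\tau-\tfrac12\mu^2w\nu\tau\big).
\]
By Girsanov's theorem, three things hold under $\tilde\P$. The law of $(S^+,S^-)$ is unchanged. The process $N$ has drift $2\gamma\lambda$, so $\log|M^0_\tau v|$ is Gaussian with mean $\log L$ and variance $(1-\gamma)\nu\tau$. The logarithm of the density is Gaussian, with mean $\mu\gamma\lambda\tau\le3d\gamma\log L$ and variance $O(\tau)$. Hence, for large $\tau$ and uniformly in $|z|\in[1/2,2]$,
\begin{equation}\label{eq:backward}
\P\big(A,\ \tfrac34L|z|<|M^0_\tau v|<\tfrac43L|z|\big)\ge L^{-4d\gamma}\big(c\tau^{-1/2}-Ce^{-c\tau}\big)\ge L^{-5d\gamma}.
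\end{equation}

Next we turn expansion into contraction. If $\det M=1$, the map $\omega\mapsto M^{-1}\omega/|M^{-1}\omega|$ of the sphere has Jacobian $|M^{-1}\omega|^{-d}$. Thus, for $\phi\ge0$,
\[
\int\phi(|M\omega|)\,d\omega=\int\phi(|M^{-1}\omega|^{-1})\,|M^{-1}\omega|^{-d}\,d\omega .
\]
Together with rotation invariance, \eqref{eq:reversal} and \eqref{eq:backward}, this gives
\[
\P\Big(\|(M^+_\tau)^{-1}\|\vee\|(M^-_\tau)^{-1}\|\le\frac L{12\sqrt d},\ \ \frac34<L|M^0_\tau z|<\frac43\Big)\ge(3L)^{-d}L^{-5d\gamma}\ge8p_0
\]
for large $\tau$. Choose $T-\tau$ so small that, with probability at least $1/2$, the matrices $M^i_t(M^i_\tau)^{-1}$ and their inverses have norm less than $4/3$ for all $t\in[\tau,T]$. This event is independent of the previous one. So the conditions on $[\tau,T]$ hold with probability at least $4p_0$. Finally, choose $R$ so that the conditions on $[0,T]$ fail with probability at most $p_0$.
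\end{proof}

Let $c_1=2^{-d}|B(0,1/4)|$. We fix $L,R,\tau,T,p_0$ as in Lemma~\ref{lem:linear}, with $L$ so large that
\begin{equation}\label{eq:Lambda}
p_0c_1^2L^{2d}\ge4\Lambda,\qquad\text{where }\Lambda=\lceil L^{d-7d\gamma}\rceil .
\end{equation}
None of these constants depends on $\eps$.

\subsection{One generation}

In this subsection $m\le r_*:=\eps^{1/(2\eps)}$. Call $x\in2\Z^d$ \emph{regular up to time $t$} if, for all $u\le t$, $\ell\le1$ and $|y|\le1$,
\[
\|M^x_u\|\vee\|(M^x_u)^{-1}\|\le R,\qquad|\Phi^\ell_{0,u}(x+y)-X^x_u-M^x_uy|\le\frac1{4R}.
\]
In that case
\begin{equation}\label{eq:ellipsoid}
\cE^x_t:=X^x_t+M^x_tB(0,\tfrac12)\subset\Phi^\ell_{0,t}(B(x,1))\qquad\text{for all }\ell\le1 .
\end{equation}
Indeed, for $w\in\cE^x_t$ the map $y\mapsto y+(M^x_t)^{-1}(w-\Phi^\ell_{0,t}(x+y))$ sends the closed unit ball into $B(0,3/4)$, so it has a fixed point. By \eqref{eq:ellipsoid}, the ellipsoids of distinct regular points are disjoint.

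Let $(x,y)$ be a pair of size $1$, and put $Z=X^y-X^x$. For $t\in[\tau,T]$, call the pair \emph{successful up to time $t$} if $x$ and $y$ are regular up to time $t$, if $|Z|<2RD$ on $[0,t]$, and if
\begin{equation}\label{eq:success}
\|(M^x_u)^{-1}\|\vee\|(M^y_u)^{-1}\|<\frac L{8\sqrt d},\qquad\frac9{16}<\frac{L|Z_u|}D<\frac{16}9\qquad\text{for }u\in[\tau,t].
\end{equation}
When $t=T$ we simply say \emph{successful}. The \emph{children at time $t$} of a pair that is successful up to time $t$ are the points $(x',y')\in(\frac2L\Z^d)^2$ with $B(x',1/L)\subset\cE^x_t$ and $B(y',1/L)\subset\cE^y_t$.

We take $\eps$ so small that $D\ge16LR$. Since $|y'-x'-Z_t|\le R$, every child is then a pair of size $1/L$. Distinct pairs have distinct children. Each pair has at least $c_1^2L^{2d}$ children. To see this, tile $\R^d$ by cubes of side $2/L$ centred at the lattice points. At least $c_1L^d$ of them meet $X^x_t+M^x_tB(0,1/4)$, because $\det M^x_t=1$. By \eqref{eq:success}, the centre $x'$ of such a cube satisfies $B(x',1/L)\subset\cE^x_t$. The same applies to $y$.

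\begin{lemma}\label{lem:one}
If $\eps$ is small enough and $m\le r_*$, every pair of size $1$ is successful with probability at least $p_0$.
\end{lemma}

\begin{proof}
It suffices to consider a sequence $\eps\to0$, with $m\le r_*$ and with pairs such that $(y-x)/D\to z$. Define
\[
S^D_t=\sum_k\int_0^t\nabla e^D_k(X^x_u)\,d\beta^k_u,\qquad dM^D=dS^D\,M^D,\qquad M^D_0=I .
\]
By Lemma~\ref{lem:pair} with $\varrho=1$, the variables $\sup_{t\le T}|\log(|Z_t|/D)|$ are tight. Hence $|Z_t|^{-2\eps}\to1-\gamma$, uniformly on $[0,T]$ in probability. Since $m^{2\eps}\le\eps$, Lemma~\ref{lem:cov}(iii) shows that the brackets of $(S^D,S^x,S^y)$ converge to those of $(S^0,S^+,S^-)$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK} and the stability of linear stochastic equations \cite[Theorem 5.4]{KP}, the triple $(M^D,M^x,M^y)$ converges in law to $(M^0,M^+,M^-)$ in the uniform topology.

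By Lemma~\ref{lem:cov}(ii) with $\varrho=D$, we have $d(Z/D)=dS^D\,(Z/D)+dN$, where $d\operatorname{tr}\langle N\rangle_t\le C\eps(1+|Z_t|/D)^4dt$. Stopping and Gronwall's inequality give $\sup_{t\le T}|Z_t/D-M^D_tz|\to0$ in probability.

The conditions in Lemma~\ref{lem:linear} define an open set of paths. So, eventually, all the conditions on $M^x$, $M^y$ and $Z$ hold with probability at least $2p_0$. Proposition~\ref{prop:linearization}, applied at $x$ and at $y$ with $\vartheta=1/(4R)$ and $p=p_0/2$, gives the remaining conditions.
\end{proof}

We now choose $\alpha_0\ge23/24$ so that, for $\alpha\in(\alpha_0,1)$, Lemma~\ref{lem:one} applies, $D\ge\max(16LR,20\sqrt d)$, and $L^{-2\eps}T>\tau$. From here on $\alpha$ is fixed. Constants may depend on $d$, $\eta$ and $\alpha$, but not on $m$.

\begin{proposition}[Concentration]\label{prop:many}
Let $N$ be large enough and $m\le r_*$. Among any $N$ distinct pairs of size $1$, at least $p_0N/2$ are successful, except on an event of probability at most $\exp(-N^{\eps/(2d)})$.
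\end{proposition}

\begin{proof}
Denote the pairs by $(x_i,y_i)$ and their success events by $A_i$. Write $X^i=X^{x_i}$.

\emph{Step 1: local noises.} Let $R_1=2RD+R+4$. Let $\cH_0\subset\cH$ be the orthogonal complement of the fields that are constant on $B(0,R_1)$. For $g\in\cH_0$ set
\[
V^i_t(g)=\sum_k\int_0^t\langle g(\cdot-X^i_u),e_k\rangle_{\cH}\,d\beta^k_u .
\]
Translations are isometries of $\cH$. So, by L\'evy's theorem, $V^i$ is a cylindrical $(\cF_t)$-Brownian motion on $\cH_0$.

For $|w|\le R_1-1$ and $\ell\le1$, the functionals $u\mapsto u^\ell(w)-u^1(0)$ and $u\mapsto\nabla u^1(w)$ are represented by elements of $\cH_0$, which depend smoothly on $(w,\ell)$. Therefore the relative positions $\Phi^\ell_{0,t}(\cdot)-X^i_t$, and the Jacobians $M^{x_i}$ and $M^{y_i}$, solve equations with smooth coefficients driven by $V^i$ alone. This holds until the relative position leaves $B(0,R_1-2)$. On $A_i$, none of the trajectories in the definition of success leaves that ball. Hence $A_i$ is measurable with respect to $V^i|_{[0,T]}$, up to a null set.

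\emph{Step 2: correlations.} By Lemma~\ref{lem:decor}, for $g,g'\in\cH_0$,
\[
|\langle g(\cdot-X^i_t),g'(\cdot-X^j_t)\rangle_{\cH}|\le k_{ij}(t)\|g\|_{\cH}\|g'\|_{\cH},\qquad k_{ij}(t)=C_3[X^i_t-X^j_t]_1^{-2\eps}.
\]
Let $\varrho=N^{1/(2d)}$. Let $F$ be the event that $|X^i-X^j|\ge\varrho$ on $[0,T]$ whenever $|x_i-x_j|\ge4\varrho$. Lemma~\ref{lem:pair} with $u=\log2$ gives $\P(F^c)\le2N^2\exp(-cN^{\eps/d})$. For each $i$ there are at most $C\varrho^d$ indices $j$ with $|x_i-x_j|<4\varrho$, since the pairs are distinct. So, on $F$ and for $t\le T$,
\begin{equation}\label{eq:schur}
\max_i\sum_jk_{ij}(t)<\vartheta:=CN^{1-\eps/d}.
\end{equation}
Let $\zeta$ be the first time at which \eqref{eq:schur} fails.

\emph{Step 3: a supermartingale.} Let $Y^i_t=\E[\exp(-1_{A_i})\mid\cF_t]$, which takes values in $[e^{-1},1]$. By Step 1 and the martingale representation theorem for $V^i$, we have $dY^i_t=Y^i_t\,dV^i_t(g^i_t)$ for a predictable $\cH_0$-valued process $g^i$. By It\^o's formula, the drift of $Y=\prod_i(Y^i)^{1/\vartheta}$ is
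\[
\frac{Y_t}{2\vartheta^2}\Big(\Big\|\sum_ig^i_t(\cdot-X^i_t)\Big\|_{\cH}^2-\vartheta\sum_i\|g^i_t\|_{\cH}^2\Big).
\]
Before $\zeta$ this is nonpositive, by \eqref{eq:schur} and Schur's test. Thus $Y_{t\wedge\zeta}$ is a bounded supermartingale, and Lemma~\ref{lem:one} gives
\[
\E[Y_T;F]\le Y_0\le\exp\big(-(1-e^{-1})p_0N/\vartheta\big).
\]
If fewer than $p_0N/2$ pairs are successful, then $Y_T\ge\exp(-p_0N/(2\vartheta))$. The probability of this event is therefore at most $\P(F^c)+\exp(-p_0N/(8\vartheta))$. Since $N/\vartheta=cN^{\eps/d}$, the claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:cascade}}\label{sec:proofcascade}

\begin{proof}
We may assume that $s=0$. Put
\[
q=\lceil4d/\eps\rceil,\qquad t_1=\frac{\tau}{1-L^{-2\eps}},\qquad t_2=\frac{T}{1-L^{-2\eps}},\qquad h_n=r_n^{2\eps}.
\]
Through the scaling \eqref{eq:scaling}, success and children are defined for pairs of size $r_n$ at any time $u$. The children have size $r_{n+1}$, and they are defined at the times in $u+h_n[\tau,T]$.

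\emph{Step 1: the times.} Let $I_n=\big(\sum_{n_0\le j<n}h_j\big)[\tau,T]$, so that $I_{n_0}=\{0\}$. Every $t\in J(r)$ lies in $I_n$ for all large $n$. Choose a finite set $\cT_n\subset I_n$ that contains the endpoints, has gaps at most $(T-\tau)h_n$, and has at most $CL^n$ elements. To each $t\in I_{n+1}$ we can then assign a deterministic time $u(t)\in\cT_n$ with $t\in u(t)+h_n[\tau,T]$.

\emph{Step 2: the populations.} For $t\in I_n$ we define a set $\cP_n(t)$ of pairs of size $r_n$. It is either empty, or divided into $\Lambda^{n-n_0}$ \emph{clusters} of $n^q$ pairs each. We start with the single cluster $\cP_{n_0}(0)=\cP$.

Let $t\in I_{n+1}$. For each cluster of $\cP_n(u(t))$, list in lexicographic order the children at time $t$ of those of its pairs that are successful up to time $t$. Form $\Lambda$ new clusters from the first $\Lambda(n+1)^q$ entries of the list. If some list is too short, set $\cP_{n+1}(t)=\emptyset$. By construction, $\cP_n(t)$ is $\cF_t$-measurable. Each of its pairs has a unique ancestor in every earlier generation.

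\emph{Step 3: the event $G$.} Put $\varrho_j=L^{\gamma j}r_j$. For $n\ge n_0$ and $u\in\cT_n$, write $X^x_t=\Phi^{r_n}_{u,t}(x)$ for $t\in[u,u+Th_n]$. Let $G$ be the event that the following hold for all such $n$, $u$ and $t$:
\begin{enumerate}[label=(\alph*)]
\item every cluster of $\cP_n(u)$ contains at least $p_0n^q/2$ successful pairs;
\item $|X^x_t-x|\le nr_n^\eps$ for every first point $x$ of a pair in $\cP_n(u)$;
\item for any two such points $x,x'$, and for $n_0\le j\le n$,
\[
\Big|\log\frac{[X^x_t-X^{x'}_t]_{\varrho_j}}{[x-x']_{\varrho_j}}\Big|\le n\Big(\frac{r_n}{\varrho_j}\Big)^\eps .
\]
\end{enumerate}
Given $\cF_u$, each single condition fails with probability at most $Ce^{-cn^2}$. For (a) this is Proposition~\ref{prop:many}, and for (c) it is Lemma~\ref{lem:pair}. For (b) it holds because $X^x$ is a Brownian motion with covariance at most $\kappa I$. Generation $n$ involves at most $C^n$ conditions. So $\P(G)\ge1-e^{-n_0}$ if $n_*$ is large, and $n_*$ does not depend on $r$.

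On $G$, by (a) and \eqref{eq:Lambda}, every list in Step 2 has at least $2\Lambda n^q\ge\Lambda(n+1)^q$ entries, again for large $n_*$. Thus no population is empty.

\emph{Step 4: proof of (i).} The first ball of a child lies in the ellipsoid of the first point of its parent. By \eqref{eq:ellipsoid} and Lemma~\ref{lem:transport}, a lower bound on the first ball of the parent at time $u(t)$ passes to the first ball of the child at time $t$. Only countably many starting times and balls are involved. So (i) follows by induction. The same argument applies to second balls and to $-f$.

\emph{Step 5: proof of (ii).} Work on $G$ and fix $t\in J(r)$. In generation $n$, the first point of a child lies within $Rr_n/2$ of the transported first point of its parent. By (b), the total displacement along a line of descent is at most
\[
\sum_{n\ge n_0}(nr_n^\eps+Rr_n)\le Cn_0r^\eps .
\]
If $C_2$ is large, all the balls of all the $\cP_n(t)$ therefore lie in a compact subset of $U$.

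Fix $j\ge n_0$ and follow two lines of descent from generation $j$ onwards. By (c), the logarithm of the $[\,\cdot\,]_{\varrho_j}$-distance between their first points changes in total by at most
\[
\sum_{n\ge j}\Big(n\Big(\frac{r_n}{\varrho_j}\Big)^\eps+R\,\frac{r_n}{\varrho_j}\Big)\le CjL^{-\gamma\eps j}\le\log2,
\]
provided that $n_*$ is large. So if two pairs of $\cP_n(t)$, with $n\ge j$, have first points within $\varrho_j$ of each other, then their ancestors in generation $j$ have first points within $3\varrho_j$ of each other.

Let $\mu_n$ be the law of the first point of a uniformly chosen pair of $\cP_n(t)$. Let $A$ be a set of diameter at most $\varrho_j$. The pairs with first point in $A$ have at most $C(\varrho_j/r_j)^d=CL^{d\gamma j}$ ancestors in generation $j$. The descendants of one ancestor lie in $\Lambda^{n-j}$ of the $\Lambda^{n-n_0}$ clusters. Hence, with constants that now also depend on $r$ and $n_0$,
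\begin{equation}\label{eq:frostman}
\mu_n(A)\le CL^{d\gamma j}\Lambda^{-j}\le CL^{-(d-\eta)j}\le C\varrho_j^{\,d-\eta},\qquad n\ge j .
\end{equation}

Let $g$ be as in (ii). Let $\mu_n'\le\mu_n$ be the part of $\mu_n$ that comes from the pairs with contrast at least $c$. Along a subsequence, $\mu'_n$ converges weakly to a measure $\mu$ of mass at least $c$, with compact support in $U$. Every neighbourhood of a point $x\in\operatorname{supp}\mu$ contains both balls of a pair with contrast at least $c$. Thus $\osc(g,x)\ge c$. The numbers $\varrho_j$ decrease geometrically, so \eqref{eq:frostman} gives $\mu(B(x,\varrho))\le C\varrho^{d-\eta}$ for all $x$ and $\varrho$. The mass distribution principle \cite[Section 4.1]{Fa} yields $\dim(\Disc(g)\cap U)\ge d-\eta$.

Finally, the sets $B(x,r_n)\times B(y,r_n)$ with $(x,y)\in\cP_n(t)$ are disjoint. By Jensen's inequality, for infinitely many $n$,
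\[
\int_U\int_U\frac{|g(x)-g(y)|^p}{|x-y|^{d+\sigma p}}\,dx\,dy\ge c'\Lambda^nr_n^{\,d-\sigma p}\ge c''L^{(\sigma p-7d\gamma)n}.
\]
The right side tends to infinity when $\sigma p>\eta$.
\end{proof}

\section{From the mean to the solution}\label{sec:proofs}

In this section $m=1$, and the constants are those of Theorem~\ref{thm:cascade}. We write ``rough'' for ``$\eta$-rough''.

\subsection{Smooth data and smooth sources}

\begin{lemma}\label{lem:initial}
There is $c_2>0$ with the following property. Let $f$ be $C^1$ on $B(x_0,\varrho)$, and suppose that $|\nabla f-v|\le|v|/2$ there, for some $v\ne0$. If $r\le c_2\varrho/N$, then there are $N$ pairs $(x,y)$ of size $r$, with $x,y\in B(x_0,\varrho)$, such that
\[
f\ge f(x_0)+|v|r\ \text{ on }B(x,2r),\qquad f\le f(x_0)\ \text{ on }B(y,2r).
\]
\end{lemma}

\begin{proof}
Every line that is parallel to $v$ and passes within $\varrho/8$ of $x_0$ contains a point $w\in B(x_0,\varrho/2)$ with $f(w)=f(x_0)$. Take $N$ such lines at mutual distance at least $4\sqrt d\,r$. For each of them, let $x$ and $y$ be points of $2r\Z^d$ nearest to $w\pm Drv/(2|v|)$. Since $D\ge20\sqrt d$, on $B(x,2r)$ we have
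\[
f-f(x_0)\ge|v|r\Big(\frac D4-\frac32(\sqrt d+2)\Big)\ge|v|r .
\]
The bound on $B(y,2r)$ follows in the same way.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Choose a ball $B(x_0,\varrho)$, with closure in $U$, on which the hypothesis of Lemma~\ref{lem:initial} holds. For large $n$ the lemma gives a set $\cP^n$ of $n^q$ pairs of size $L^{-n}$. Apply Theorem~\ref{thm:cascade} to $\cP^n$, with $s=0$, $r=L^{-n}$ and $n_0=n$.

On an event of probability at least $1-e^{-n}$, part (i) shows that $K_{0,t}f$ has contrast at least $|v|L^{-n}$ on all the pairs of the cascade, for all $t\in J(L^{-n})$. Since $nL^{-n\eps}\to0$, part (ii) shows that $K_{0,t}f$ is rough in $U$ for all these $t$. By the Borel--Cantelli lemma, almost surely this happens for all large $n$. Consecutive intervals $J(L^{-n})$ overlap, because $t_1<L^{-2\eps}t_2$. So they cover an interval $(0,t_*)$.
\end{proof}

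\begin{proof}[Proof of Theorem~\ref{thm:forced}]
Let $\cP^n$ be as in the previous proof. For large $n$, choose $s\in(0,t)$ with $t\in s+J(L^{-n})$. For $h\in(0,s)$ put
\[
f_h=\frac1h\int_{s-h}^sK_{u,s}f\,du,\qquad\psi=\frac1h\int_{s-h}^sK_{u,t}f\,du=K_{s,t}f_h .
\]
By Lemma~\ref{lem:speed} we can choose $h$ so that the following holds with probability at least $1-e^{-n}$: we have $f_h\ge f(x_0)+|v|L^{-n}$ on the first balls of $\cP^n$, and $f_h\le f(x_0)$ on the second balls. By Theorem~\ref{thm:cascade}, $\psi$ is rough in $U$ with probability at least $1-2e^{-n}$.

We conclude by the usual argument behind Gaussian zero--one laws. Let $Z=\beta^0_s-\beta^0_{s-h}$, and split off from $\beta^0$ its component along $Z$. The field \eqref{eq:forced} then takes the form $\Theta'+Z\psi$, where $Z$ is independent of $(\Theta',\psi)$. Let $V$ be one of the countably many linear subspaces described after Definition~\ref{def:rough}. If $\psi\notin V$, then $\Theta'+z\psi\in V$ for at most one $z\in\R$. Since $Z$ has no atoms, \eqref{eq:forced} is rough in $U$ with probability at least $1-2e^{-n}$. Now let $n\to\infty$.
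\end{proof}

\subsection{General data}

A general solution is too irregular to provide the initial pairs. By the next lemma, it is enough that its mean provides them. Put $N_*=n_*^q$.

\begin{lemma}\label{lem:mean}
Let $g$ be a deterministic datum and let $s\ge0$. Let $\cP$ be a set of $N_*$ pairs of size $r\le r_*$, and let $U$ be a ball that contains the $C_2n_*r^\eps$-neighbourhood of their points. Suppose that there are $b\in\R$ and $c,A>0$ such that $P_{\kappa s}g\ge b+c$ on the first balls, $P_{\kappa s}g\le b$ on the second balls, and $P_{\kappa s}(g^2)\le A$ on all the balls. Then
\[
\P(K_{0,t}g\text{ is rough in }U)\ge\frac{c^2}{64A},\qquad t\in s+J(r).
\]
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:cascade} at time $s$ with $n_0=n_*$. The event $G$ has probability at least $1/2$. It is $\cF^s$-measurable, and so are the sets $\cP_n(t)$. Let $\Delta$ be the contrast of $K_{0,t}g$ on a pair of $\cP_n(t)$. By \eqref{eq:moments} and Theorem~\ref{thm:cascade}(i), on $G$ we have
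\[
\E[\Delta\mid\cF^s]\ge c,\qquad\E[\Delta^2\mid\cF^s]\le4A .
\]
The Cauchy--Schwarz inequality gives $\P(\Delta\ge c/2\mid\cF^s)\ge p:=c^2/(16A)$.

Let $\phi_n$ be the fraction of $\cP_n(t)$ on which the contrast is at least $c/2$. On $G$ its conditional mean is at least $p$. Hence $\P(G,\ \phi_n\ge p/2)\ge p/4$. By Fatou's lemma, with probability at least $p/4$ this event occurs for infinitely many $n$. We conclude by Theorem~\ref{thm:cascade}(ii).
\end{proof}

To obtain an almost sure statement we need $c^2/A$ to stay bounded below along a sequence of small scales. A small amount of Sobolev regularity is enough for this.

\begin{lemma}\label{lem:select}
Let $f\in H^\sigma\cap L^\infty$ for some $\sigma\in(0,1)$, and suppose that $f$ is not constant on the ball $U$. Put $V_u=P_u(f^2)-(P_uf)^2>0$. Then there are $c>0$, a sequence $u_j\to0$, and points $x_j$ in a compact subset of $U$, such that
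\[
u_j|\nabla P_{u_j}f(x_j)|^2\ge c\,V_{4u_j}(x_j).
\]
\end{lemma}

\begin{proof}
Take $0\le\phi\in C_c^\infty(U)$, positive on a ball on which $f$ is not constant. Put $A(u)=\int\phi V_u$ and $I(u)=\int\phi|\nabla P_uf|^2$. Then $\liminf_{u\to0}I(u)>0$. We have
\[
\partial_uV_u=\tfrac12\Delta V_u+|\nabla P_uf|^2,\qquad\int V_u=\|f\|_{L^2}^2-\|P_uf\|_{L^2}^2\le Cu^\sigma .
\]
Hence $A'(u)=I(u)+O(u^\sigma)$. For small $u$ it follows that $0<A'(u)\le2I(u)$ and $cu\le A(u)\le Cu^\sigma$.

Suppose that the conclusion fails. Then $uI(u)=o(A(4u))$ as $u\to0$. Put $a_j=A(4^{-j})$ and $b_j=a_{j+1}/a_j$. Integrating $A'$ gives $a_j-a_{j+1}=o(a_{j-1})$, that is,
\[
1-b_j=o(1/b_{j-1}).
\]
Since $a_j\ge c4^{-j}$, we have $b_{j-1}\ge1/8$ for infinitely many $j$. For large $j$, this inequality implies $b_j\ge1/2$. By induction $b_j\ge1/2$ for all large $j$, and therefore $b_j\to1$. This contradicts $a_j\le C4^{-\sigma j}$.
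\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(ii) The function $P_{\kappa t}\theta_0$ is real analytic and not constant. So its gradient $v$ is nonzero at some $x_0\in U$. For all $s$ close to $t$, the hypothesis of Lemma~\ref{lem:initial} holds for $P_{\kappa s}\theta_0$ on a fixed ball around $x_0$ with closure in $U$. Take $r$ small, and take $s$ with $t\in s+J(r)$. The claim follows from Lemmas~\ref{lem:initial} and~\ref{lem:mean}, with $A=\|\theta_0\|_{L^\infty}^2$.

(i) Fix a ball $U$, and put $p(f,t)=\P(K_{0,t}f\text{ is rough in }U)$. We first show that
\begin{equation}\label{eq:density}
\limsup_{h\to0}\frac1h\int_0^hp(f,t)\,dt>0
\end{equation}
for every $f$ as in Lemma~\ref{lem:select}. In this part, constants may depend on $f$ but not on $j$. Let $(u,x_0)=(u_j,x_j)$, and set
\[
g=\frac{f-P_{4u}f(x_0)}{V_{4u}(x_0)^{1/2}} .
\]
Then $P_{4u}(g^2)(x_0)=1$, and $v=\nabla P_ug(x_0)$ satisfies $|v|\ge c/\sqrt u$. For $|x-x_0|\le\sqrt u$, the kernels of $P_u$ and of $u\nabla^2P_u$ at $x$ are bounded by a constant times the kernel of $P_{4u}$ at $x_0$. Thus
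\[
P_u(g^2)\le C,\qquad u|\nabla^2P_ug|\le C\qquad\text{on }B(x_0,\sqrt u).
\]
So Lemma~\ref{lem:initial} applies to $P_ug$, with $\varrho=c'\sqrt u$, $N=N_*$ and $r=c''\sqrt u$, for small constants $c'$ and $c''$. The gap $|v|r$ is bounded below. Lemma~\ref{lem:mean} with $s=u/\kappa$ now gives a lower bound for $p(f,t)=p(g,t)$ on $s+J(r)$, uniformly in large $j$. Since $s=O(r^2)=o(r^{2\eps})$, this interval occupies a fraction of $[0,s+t_2r^{2\eps}]$ that is bounded below. This proves \eqref{eq:density}.

We now use anomalous regularization. By \cite[Theorem 1.3]{DGP}, and see also \cite{GGM}, for $\theta_0\in L^2$, $0<\sigma<1-\alpha$ and $t<\infty$,
\[
\int_0^t\E\|\theta_s\|^2_{H^\sigma}\,ds<\infty .
\]
In particular, for almost every $s$ we have $\theta_s\in H^\sigma\cap L^\infty$ almost surely.

Let $E_s\in\cF_s$ be the event that $\theta_s$ is not rough in $U$. By Lebesgue's density theorem and Fubini's theorem, for almost every $s$,
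\[
\frac1h\int_0^h1_{\{\theta_{s+t}\text{ is rough in }U\}}\,dt\longrightarrow0\quad\text{as }h\to0,\qquad\text{almost surely on }E_s .
\]
Condition on $\cF_s$, and use dominated convergence and the Markov property. We find that $\frac1h\int_0^hp(\theta_s,t)\,dt\to0$ almost surely on $E_s$. This holds first along $h=2^{-n}$, and hence for all $h\to0$. By \eqref{eq:density}, $\theta_s$ is constant on $U$ almost surely on $E_s$.

By Fubini's theorem, the alternative in (i) therefore holds almost surely, at almost every time, in all rational balls at once. If $\theta_t$ is not constant on a ball, then it is not constant on some rational ball inside it. Roughness in the smaller ball implies roughness in the larger one, and the proof is complete.
\end{proof}

\appendix
\section{Estimates on the covariance}\label{app}

We write $u^0=u$, and we normalize the Fourier transform so that $\hat\chi(0)=1$. The tensor $\cC$ is defined in \eqref{eq:C}.

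\begin{lemma}\label{lem:cov}
Let $\eps\le1/4$ and $m\in(0,1]$. The following bounds hold with $C=C(d,\chi)$.
\begin{enumerate}[label=(\roman*)]
\item For $\ell,\ell'\ge0$,
\[
\sum_k|e_k^\ell(x)-e_k^{\ell'}(x')|^2\le C(|x-x'|+|\ell-\ell'|)^{2\alpha}.
\]
\item For $\ell,\ell'\le\varrho$, $R\ge1$ and $|y|\le R\varrho$,
\[
\sum_k|e_k^\ell(x+y)-e_k^{\ell'}(x)-\nabla e_k^\varrho(x)y|^2\le C\eps R^4\varrho^{2\alpha}.
\]
\item For $\ell,\ell'\ge1$ and $\varrho=\max(\ell,\ell',|x-x'|)$,
\[
\Big|\sum_k\nabla e_k^\ell(x)\otimes\nabla e_k^{\ell'}(x')-\varrho^{-2\eps}\cC\Big|\le C(\eps+m^{2\eps}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We use the identity $\sum_ke_k(x)e_k(x')^\top=Q_m(x-x')$ and formula \eqref{eq:Q}.

(i) For $\ell=\ell'=0$ the sum is at most
\[
C\eps\int\min(1,|x-x'||\xi|)^2|\xi|^{-d-2\alpha}d\xi=C\eps\Big(\frac1{2\eps}+\frac1{2\alpha}\Big)|x-x'|^{2\alpha}.
\]
The general case follows by Minkowski's inequality.

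(ii) The Fourier multiplier is $\hat\chi(\ell\xi)e^{i\xi\cdot y}-\hat\chi(\ell'\xi)-i(\xi\cdot y)\hat\chi(\varrho\xi)$. Since $\hat\chi$ is an even Schwartz function, the modulus of the multiplier is at most $CR^2\min(1,\varrho|\xi|)^2$. So the sum is at most
\[
C\eps R^4\int\min(1,\varrho|\xi|)^4|\xi|^{-d-2\alpha}d\xi\le C\eps R^4\varrho^{2\alpha}.
\]

(iii) The entry $(ij,i'j')$ of the sum is
\[
2\eps\int\hat\chi(\ell\xi)\hat\chi(\ell'\xi)e^{i\xi\cdot(x-x')}\Big(\delta_{ii'}-\frac{\xi_i\xi_{i'}}{|\xi|^2}\Big)\frac{\xi_j\xi_{j'}\,d\xi}{(m^2+|\xi|^2)^{d/2+\alpha}} .
\]
Replacing $m$ by $0$ changes it by at most $C\eps\int\min(1,m^2/|\xi|^2)|\xi|^{2\eps-d}d\xi\le Cm^{2\eps}$. Now use a smooth partition of unity to split the integral into the region $|\xi|\le2/\varrho$ and the shells $|\xi|\asymp2^n/\varrho$, $n\ge1$. In the first region, the product of the first three factors is $1+O(\varrho|\xi|)$. Its contribution is therefore $\varrho^{-2\eps}(\cC+O(\eps))$. The $n$th shell contributes $O(\eps2^{-(1-2\eps)n})$. This follows from the decay of $\hat\chi$ if $\varrho\in\{\ell,\ell'\}$, and from one integration by parts if $\varrho=|x-x'|$. Summing over $n$ gives the claim.
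\end{proof}

\begin{lemma}\label{lem:decor}
Let $R_1\ge1$, and let $\cH_0\subset\cH$ be the orthogonal complement of the fields that are constant on $B(0,R_1)$. There is $C_3=C_3(d,\alpha,R_1)$ such that, for all $m\in(0,1]$, $g,g'\in\cH_0$ and $z\in\R^d$,
\[
|\langle g,g'(\cdot-z)\rangle_{\cH}|\le C_3[z]_1^{-2\eps}\|g\|_{\cH}\|g'\|_{\cH}.
\]
\end{lemma}

\begin{proof}
Write $B=\bar B(0,2R_1)$. Let $u\in\cH$ be smooth near $B$, and put $v=u-u(0)$. On $B$ we have $v_i=\sum_j\partial_jA_{ij}$, where $A$ is the antisymmetric matrix
\[
A_{ij}(x)=\int_0^1t^{d-2}\big(v_i(tx)x_j-v_j(tx)x_i\big)\,dt .
\]
Take $\phi\in C_c^\infty(B(0,2R_1))$ equal to $1$ on $B(0,R_1)$, and set $\tilde u_i=\sum_j\partial_j(\phi A_{ij})$. This field is divergence-free, and $u-\tilde u$ is constant on $B(0,R_1)$. Since $d/2+\alpha\le d$ and $m\le1$, we have $\|\tilde u\|_{\cH}\le C\|\tilde u\|_{C^d}$. Hence
\begin{equation}\label{eq:local}
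|\langle g,u\rangle_{\cH}|=|\langle g,\tilde u\rangle_{\cH}|\le C\|g\|_{\cH}\|\nabla u\|_{C^d(B)},\qquad g\in\cH_0 .
\end{equation}

Next, $|\nabla^jQ_m(x)|\le C_j|x|^{2\alpha-j}$ for $j\ge2$ and $x\ne0$, uniformly in $m$. Indeed, by integration by parts, the shell $|\xi|\asymp2^n$ in \eqref{eq:Q} contributes at most $C2^{n(j-2\alpha)}(1+2^n|x|)^{-j}$, and we sum over $n\in\Z$.

For $|z|\le8R_1$ the lemma follows from the Cauchy--Schwarz inequality. Let $|z|>8R_1$ and $u=g'(\cdot-z)$. For $x$ near $B$ and $w\in\R^d$, the reproducing property gives
\[
w\cdot u(x)=\langle g',Q_m(\cdot+z-x)w\rangle_{\cH}.
\]
The field $Q_m(\cdot+z-x)w$ is smooth near $B$, and it depends smoothly on $x$. By \eqref{eq:local} for $g'$, we may differentiate in $x$. Each term that arises in a derivative of $u$ contains at least two derivatives of $Q_m$. So $\|\nabla u\|_{C^d(B)}\le C\|g'\|_{\cH}|z|^{-2\eps}$. Applying \eqref{eq:local} to $g$ completes the proof.
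\end{proof}

\end{document}
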